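# Multidimensional Scaling with Relative Error in Low Dimensional Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study *multidimensional scaling* (MDS), which places $n$ objects in $\mathbb R^k$ so as to minimize the stress $\sum_{i<j}(M_{ij}-\|x_i-x_j\|)^2$ for given dissimilarities $M_{ij}$. For $k\ge2$, the best earlier guarantee that we know of has additive error $\delta\|M\|^2$ and running time exponential in $1/\delta$. We give a deterministic algorithm that achieves stress $(1+\epsilon)\mathrm{OPT}+\delta\|M\|^2$ in time $n^{\mathrm{poly}(k,1/\epsilon,\log(1/\delta))}$. For integer dissimilarities at most $\Lambda$, it yields a $(1+\epsilon)$-approximation in time $2^{\mathrm{poly}(k,1/\epsilon,\log n\Lambda)}$. The algorithm loosely resembles the peeling and grid technique that Ding and Xu developed for chromatic clustering. Its main new ingredient is a *Cut Lemma*, which shows that the interaction between the two sides of a suitable hyperplane is captured by a few sums. The scheme extends to instances in which each object has its own set of allowed locations.

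## 1 Introduction

Representing objects by points in a low dimensional space is a basic task in data analysis. When the input consists of pairwise dissimilarities, the standard objective is the *stress*, the total squared difference between the dissimilarities and the distances of the points [Kru64]. In practice it is minimized by local methods such as majorization [dL77], which have no approximation guarantee.

This paper asks whether the minimum stress can be approximated within a factor $1+\epsilon$. The problem is also known as *$k$-Euclidean Metric Violation*. We show that quasi-polynomial time suffices in every fixed dimension, for quasi-polynomially bounded integer inputs.

**Motivation:** MDS is most useful when the data are nearly $k$-dimensional, as when a sensor network or a molecule is reconstructed from noisy distances. There the optimum measures the noise, while $\|M\|^2=\sum_{i<j}M_{ij}^2$ measures the size of the object. An additive error $\delta\|M\|^2$ can then exceed the optimum by an arbitrary factor.

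**Related works:** Classical scaling [YH38, Tor52] finds a placement of stress zero if one exists, but otherwise it optimizes a different objective. Minimizing stress is NP-hard already for $k=1$ [CD06]. Dhamdhere [Dha04] obtained a logarithmic approximation on the line and asked for an approximation scheme. For the *maximum* error in the plane, Bădoiu et al. [BDHI06] gave a constant approximation in pseudo-quasi-polynomial time. The differently weighted Kamada–Kawai objective has algorithms whose guarantees contain additive terms [DHK+21, BCH+23].

The closest work is by Anderson, Bakshi and Hopkins [ABH25]. They achieve stress $\mathrm{OPT}+\delta\|M\|^2$ in time $(nB)^{\mathrm{poly}(k,1/\delta)}$ for $B$-bit entries. They note that no efficient approximation algorithm was previously known for $k>1$, and they present their result as a step toward a multiplicative scheme. We know of no earlier multiplicative guarantee for stress with $k\ge2$.

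### 1.1 Main Results and Techniques

- **Relative error with a small additive term (Theorem 1):** We achieve stress $(1+\epsilon)\mathrm{OPT}+\delta\|M\|^2$ in time $n^{\mathrm{poly}(k,1/\epsilon,\log(1/\delta))}$. Taking $\epsilon=\delta$ recovers the guarantee of [ABH25]. For fixed $\epsilon$, the exponent is only polylogarithmic in $1/\delta$.

- **$(1+\epsilon)$-approximation (Theorem 2):** For integer entries at most $\Lambda$, we remove the additive term in time $2^{\mathrm{poly}(k,1/\epsilon,\log n\Lambda)}$. This is quasi-polynomial whenever $k$ and $\log\Lambda$ are polylogarithmic in $n$. Such instances are therefore not APX-hard unless NP has quasi-polynomial time algorithms.

- **Extension to constrained MDS (Theorem 4):** The same bound holds when each object must be placed in its own set of integer points.

We do not obtain a polynomial time multiplicative scheme, and the exponent in Theorem 2 depends on $\log\Lambda$. Removing these two limitations remains open.

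Our algorithm loosely resembles the method of Ding and Xu [DX12]. They peel off the part of an unknown cluster that known centers already explain. Their Simplex Lemma then recovers the mean of the cluster from the means of its parts, on a grid whose size does not depend on the dimension. The error is measured against the optimal cost, not against the size of the data.

We work with a known placement $Y$. We peel off the distances that $Y$ explains, and then a few rows of the residual matrix. What we need to know about a better placement reduces to a few sums, which lie on a grid and add up over the parts of a set. The row-peeling step is linear-algebraic and loosely analogous to the Simplex Lemma.

The difficulty specific to MDS comes from nearly flat placements. Distant points notice a sideways move only to second order, while nearby points notice it to first order. So there are many local decisions, at many scales. We organize them in a tree of hyperplane cuts, and the Cut Lemma controls the close pairs that a cut separates.

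Several ingredients are borrowed:

- dynamic programming over a geometric dissection [Aro98];
- low rank approximation of the blocks of a distance kernel [GR87];
- enumeration of the statistics of a low rank approximation [FK99];
- adaptive row selection [DRVW06];
- entrywise low rank approximation by dimension reduction [ALSV13].

## 2 Preliminaries

For a symmetric matrix $A$ with zero diagonal, let $\|A\|^2=\sum_{i<j}A_{ij}^2$. A subscript restricts the sum to a set of pairs, or to the pairs inside a set of indices. The Frobenius and spectral norms are $\|\cdot\|_F$ and $\|\cdot\|_2$.

We assume that $n\ge2$ and that all accuracy parameters are reciprocals of positive integers. Running times omit a factor polynomial in the input length. Every "poly" has absolute constant degree.

**Definition 1 (MDS).** The input is $k$ and a symmetric nonnegative rational $n\times n$ matrix $M$ with zero diagonal. A *placement* is a tuple $X=(x_1,\dots,x_n)$ of points in $\mathbb R^k$, and $D(X)$ is its distance matrix. Its *error* is $e(X)=\|M-D(X)\|$ and its *stress* is $e(X)^2$. The minimum stress is $\mathrm{OPT}$.

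The minimum is attained, and $\mathrm{OPT}\le\|M\|^2$. If $X$ is *centered*, meaning $\sum_i x_i=0$, then $\|D(X)\|^2=n\sum_i\|x_i\|^2$.

**Definition 2 (Grid MDS).** The input also contains an integer $G\ge\max(k,2)$ and nonempty subsets $\Gamma_1,\dots,\Gamma_n$ of $\Gamma=\{-G,\dots,G\}^k$. The entries of $M$ are at most $2nG$. A placement is *feasible* if $x_i\in\Gamma_i$ for all $i$. The minimum error of a feasible placement is $e^*$.

We use two known facts.

**Fact 1 ([Sch38]).** For $t\ge0$, the kernel $\exp(-t\|x-x'\|)$ on $\mathbb R^k$ is positive semidefinite.

**Fact 2 ([JL84, EIO02]).** Let $K$ be an $m\times m$ positive semidefinite matrix with unit diagonal, whose entries can be approximated in polynomial time, and let $0<\tau<1$. In deterministic time $\mathrm{poly}(m,1/\tau)$ one can compute an integer $P\le\mathrm{poly}(\log m,1/\tau)$ and integer vectors $f_1,\dots,f_m$, of dimension $O(\tau^{-2}\log m)$ and norm at most $2P$, such that
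$$|P^{-2}\langle f_u,f_v\rangle-K_{uv}|\le\tau\qquad\text{for all }u,v.$$

Fact 2 is the derandomized Johnson–Lindenstrauss lemma, applied to the origin and approximate Gram vectors of $K$, followed by rounding.

## 3 Approximation from Grid MDS

Section 4 (Theorem 3) shows that for $\xi\le1/2$, a feasible placement for Grid MDS with
$$e(X)\le(1+2\xi)e^*+7n \tag{1}$$
can be found in time $n^{\mathrm{poly}(k,1/\xi,\log G)}$. Here we derive our two main theorems from that result.

**Theorem 1.** *A deterministic algorithm finds a placement of stress at most $(1+\epsilon)\mathrm{OPT}+\delta\|M\|^2$ in time $n^{\mathrm{poly}(k,1/\epsilon,\log(1/\delta))}$.*

**Theorem 2.** *If the entries of $M$ are integers in $[0,\Lambda]$, a deterministic algorithm finds a placement of stress at most $(1+\epsilon)\mathrm{OPT}$ in time $2^{\mathrm{poly}(k,1/\epsilon,\log n\Lambda)}$.*

We need two lemmas to make $G$ independent of $n$. The first is the majorization step of [dL77].

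**Lemma 1.** *Some optimal placement satisfies $\|x_i\|\le\frac1n\sum_jM_{ij}$ for all $i$.*

*Proof.* Let $X^*$ be optimal and centered. Let $u_{ij}$ be the unit vector along $x_i^*-x_j^*$, or $0$ if the two points coincide. Put $b_i=\sum_jM_{ij}u_{ij}$, so that $\sum_ib_i=0$. Since $\|x_i-x_j\|\ge\langle u_{ij},x_i-x_j\rangle$, every centered $X$ satisfies
$$e(X)^2\le\|M\|^2+\sum_i\big(n\|x_i\|^2-2\langle b_i,x_i\rangle\big),$$
with equality at $X^*$. The right side is minimized by the centered placement $x_i=b_i/n$, which is therefore optimal. ∎

Let $M\ne0$, $\mu=\|M\|/n$ and $\zeta\le1/80$. Call $i$ *heavy* if $\sum_jM_{ij}^2>n\mu^2/\zeta^2$, and *light* otherwise. Let $V_1$ and $V_0$ be the sets of heavy and light indices. Then $|V_1|<2\zeta^2n$ and $|V_0|\ge n/2$. Let $\mathcal P$ be the set of pairs that meet $V_1$.

**Lemma 2.** *Let $X$ be a centered placement of $V_0$ with error at most $2\|M\|$. Extend it by placing each heavy $i$ at distance $a_i=\frac1{|V_0|}\sum_{j\in V_0}M_{ij}$ from the origin. If $X^*$ is optimal, then*
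$$\|M-D(X)\|_{\mathcal P}^2\le\|M-D(X^*)\|_{\mathcal P}^2+40\zeta\|M\|^2.$$

*Proof.* For a placement $W$, define $Q(W)$ on $\mathcal P$ by $Q_{ij}=\|w_i\|$ if $i$ is heavy and $j$ is light, and $Q_{ij}=0$ if both are heavy. By the triangle inequality,
$$\|D(W)-Q(W)\|_{\mathcal P}^2\le2|V_1|\sum_i\|w_i\|^2\le4\zeta^2n\sum_i\|w_i\|^2.$$

Center $X^*$. Then $n\sum_i\|x_i^*\|^2=\|D(X^*)\|^2\le4\|M\|^2$.

For $X$ we have $|V_0|\sum_{j\in V_0}\|x_j\|^2\le9\|M\|^2$ and $|V_0|\sum_{i\in V_1}a_i^2\le\|M\|^2$. Hence $n\sum_i\|x_i\|^2\le20\|M\|^2$.

So replacing $D$ by $Q$ changes the two errors on $\mathcal P$ by at most $4\zeta\|M\|$ and $9\zeta\|M\|$. The mean is the best constant fit, so $\|M-Q(X)\|_{\mathcal P}\le\|M-Q(X^*)\|_{\mathcal P}$. Therefore
$$\|M-D(X)\|_{\mathcal P}\le\|M-D(X^*)\|_{\mathcal P}+13\zeta\|M\|.$$
Squaring and using $e(X^*)\le\|M\|$ proves the lemma. ∎

*Proof (of Theorem 1).* The case $M=0$ is trivial. Set
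$$\zeta=\delta/80,\qquad \xi=\epsilon/8,\qquad G_0=64k/(\epsilon\delta),\qquad G=4G_0/\zeta.$$
Multiply $M$ by a power of two so that $G_0\le\mu<2G_0$. Its entries are then at most $n\mu\le2|V_0|G$.

Let $\mathrm{OPT}_0$ be the optimum of the instance induced on $V_0$. By Lemma 1 and Cauchy–Schwarz, that instance has an optimal placement with $\|x_i\|\le\sqrt2\mu/\zeta<G$. Rounding coordinates toward zero changes each distance by at most $2\sqrt k$. So the grid instance on $V_0$ with all $\Gamma_i=\Gamma$ has $e^*\le\sqrt{\mathrm{OPT}_0}+2n\sqrt k$.

By (1), we obtain a placement of $V_0$ with error at most $(1+2\xi)\sqrt{\mathrm{OPT}_0}+11n\sqrt k$. Since $(a+b)^2\le(1+\xi)a^2+2b^2/\xi$, its stress is at most
$$(1+\epsilon)\mathrm{OPT}_0+1936\,n^2k/\epsilon\le(1+\epsilon)\mathrm{OPT}_0+\tfrac\delta2\|M\|^2.$$
Center this placement and extend it by Lemma 2. As $\mathrm{OPT}_0\le\|M-D(X^*)\|^2_{V_0}$, the total stress is at most $(1+\epsilon)\mathrm{OPT}+\delta\|M\|^2$. The running time follows from $\log G=O(\log(2k/(\epsilon\delta)))$. ∎

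**Lemma 3.** *Let the entries of $M$ be integers in $[0,\Lambda]$. In polynomial time one can decide whether $\mathrm{OPT}=0$, and if so describe a placement of stress zero. Otherwise $\mathrm{OPT}\ge(2k\Lambda)^{-Ck}$ for an absolute constant $C$ (see Appendix for the proof).*

*Proof (of Theorem 2).* If $\mathrm{OPT}>0$, apply Theorem 1 with $\epsilon/2$ and $\delta=\epsilon(2k\Lambda)^{-Ck}/(2n^2\Lambda^2)$. Then $\delta\|M\|^2\le\frac\epsilon2\mathrm{OPT}$. ∎

## 4 $(1+\epsilon)$-Approximation Algorithm

This section solves Grid MDS. We first prove two standalone lemmas, and then use them to improve a given placement.

### 4.1 Peeling Lemma and Cut Lemma

The first lemma is loosely analogous to the Simplex Lemma. It confines every weighted sum of the rows of a matrix, up to a small error, to one subspace whose dimension does not depend on the size of the matrix.

**Lemma 4 (Peeling Lemma).** *Let $E$ be an integer matrix and $0<\gamma<1$. In polynomial time one can choose at most $\gamma^{-4}$ linearly independent rows with the following property. If $\tilde E$ is obtained by projecting every row of $E$ onto their span, then $\|E-\tilde E\|_2\le\gamma\|E\|_F$. Consequently, every matrix $B$ of rank at most $R$ satisfies*
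$$|\langle E-\tilde E,B\rangle|\le\gamma\sqrt R\,\|E\|_F\|B\|_F.$$

*Proof.* Start with no rows. Let $F=E-\tilde E$ be the current residual, with rows $f_i$, and suppose that $\|FF^T\|_F^2>\gamma^4\|E\|_F^4$. We have $\sum_i\|Ff_i\|^2=\|FF^T\|_F^2$ and $\sum_i\|f_i\|^2\le\|E\|_F^2$. So some $f_i\neq0$ satisfies
$$\|Ff_i\|^2/\|f_i\|^2>\gamma^4\|E\|_F^2.$$
Choosing row $i$ decreases $\|F\|_F^2$ by exactly this ratio. Hence the process stops after at most $\gamma^{-4}$ steps, and then $\|F\|_2^4\le\|FF^T\|_F^2\le\gamma^4\|E\|_F^4$. The last assertion holds because the singular values of $B$ sum to at most $\sqrt R\|B\|_F$. ∎

Now fix a *reference placement* $Y\in\Gamma^n$. A *placed object* is a pair $p=(i,x)$ with $x\in\Gamma$. For $p=(i,x)$ and $q=(j,x')$, define
$$\Delta=\|x-x'\|-\|y_i-y_j\|,\qquad Z=\|x-x'\|+\|y_i-y_j\|,\qquad S=\Delta Z.$$
Then $|\Delta|\le Z$. Moreover, $S$ is a difference of squared distances, so it is an inner product in dimension $2k+2$:
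$$S=\Big\langle\big(\|x\|^2-\|y_i\|^2,\;1,\;x,\;y_i\big),\ \big(1,\;\|x'\|^2-\|y_j\|^2,\;-2x',\;2y_j\big)\Big\rangle. \tag{2}$$
A placement $X$ turns any such function into a matrix, by evaluation at $((i,x_i),(j,x_j))$. For example, $\Delta(X)=D(X)-D(Y)$.

Set
$$H=\lceil\log_2G\rceil+2,\qquad h=3kH+1,\qquad \kappa=2^{21}k^3H^2.$$

**Definition 3 (Split and tree).** Let $N\subseteq[n]$ be nonempty. Its *width* $w$ is the largest extent of $\{y_i:i\in N\}$ along a coordinate axis. Put $r=kw$, which bounds the diameter of these points.

- If $w\ge1$, let $\ell$ be the first axis of extent $w$, with range $[a,a+w]$. A *split* consists of a center $c\in\Gamma$ and a threshold $t\in(\mathbb Z+\frac12)\cap[a+\frac w4,a+\frac{3w}4]$. Its sides are $N^-=\{i\in N:y_i(\ell)<t\}$ and $N^+=N\setminus N^-$. Put $\rho_i=|y_i(\ell)-t|$. The split has weight $1$.
- If $w=0$, then $N$ is a *leaf*. A split consists only of a center $c\in\Gamma$. Put $N^-=N^+=N$ and $\rho_i=\frac12$. The split has weight $\frac12$.

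The *block* of a split is $N^-\times N^+$. A *tree* has root $[n]$ and a split at every node. The children of a node that is not a leaf are its two sides.

When $w\ge1$, there are at least $\max(1,\lfloor w/2\rfloor)\ge w/3$ thresholds, and both sides are nonempty. A split multiplies the extent along its axis by at most $3/4$. So each axis is split at most $3H$ times along a path, and a path has at most $h$ nodes. For every tree and every symmetric $A$ with zero diagonal,
$$\sum_{\text{nodes}}\text{weight}\cdot\sum_{(i,j)\in\text{block}}A_{ij}^2=\|A\|^2. \tag{3}$$

**Definition 4 (Scale).** Fix a split of $N$. A placed object $p=(i,x)$ with $i\in N$ is *inner* if $\|x-c\|\le2r$, and *outer* otherwise. Its *scale* $s(p)$ is the largest integer power of two that does not exceed $\rho_i$ if $p$ is inner, or $\|x-c\|$ if $p$ is outer. For two placed objects, let $\sigma=\max(s(p),s(q))$ and
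$$g(p,q)=\begin{cases}S^2/\sigma^2&\text{if both are inner,}\\ \sigma^2&\text{otherwise.}\end{cases}$$

Thus the outer objects are peeled into spherical shells around $c$, and the inner objects into slabs along the cut. There are $O(\log G)$ scales. Every outer scale exceeds both $r$ and every inner scale.

The function $g$ will bound our approximation error. It is large for pairs close to the cut, but a good cut keeps its total under control.

**Lemma 5 (Cut Lemma).** *For every $X\in\Gamma^n$ and every nonempty $N\subseteq[n]$, some split of $N$ satisfies*
$$\sum_{(i,j)\in N^-\times N^+}g_{ij}(X)\le\kappa\,\|\Delta(X)\|_N^2.$$

*Proof.* Choose $i_0\in N$ to minimize $\sum_{j\in N}\Delta_{i_0j}^2$. This sum is at most $2\|\Delta\|_N^2/|N|$. Let $c=x_{i_0}$. This determines which objects are inner, independently of the threshold.

*Pairs with an outer object.* If $j$ is outer, then $\|x_j-c\|>2r\ge2\|y_j-y_{i_0}\|$, so $\|x_j-c\|\le2\Delta_{i_0j}$. For each pair considered here, $\sigma\le\|x_j-c\|$ for one of its outer members $j$. Each index occurs in at most $2|N|$ pairs of the block. These pairs therefore contribute at most
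$$2|N|\cdot4\sum_{j\in N}\Delta_{i_0j}^2\le16\|\Delta\|_N^2.$$

*Inner pairs.* At a leaf these have $S=0$, so assume $w\ge1$. Let $I$ be the set of inner indices, and let $S_I$ be the $I\times I$ submatrix of $S(X)$. On $I$ we have $Z\le5r$, so
$$\|S_I\|_F^2\le50k^2w^2\|\Delta\|_N^2. \tag{4}$$

By (2), $S_I$ has rank at most $2k+2$. Let $\Pi$ be the orthogonal projector onto its column space. Put $\alpha_i=\Pi_{ii}$, and let $\omega_j$ be the squared norm of column $j$ of $S_I$. Since $S_I=\Pi S_I$, Cauchy–Schwarz gives
$$S_{ij}^2\le\alpha_i\omega_j,\qquad\text{where}\quad \sum_i\alpha_i\le2k+2\quad\text{and}\quad\sum_j\omega_j=\|S_I\|_F^2.$$
Also $\sigma^2\ge\rho_i\rho_j/4$. So the inner pairs contribute at most
$$4\Big(\sum_{i\in I}\frac{\alpha_i}{\rho_i}\Big)\Big(\sum_{j\in I}\frac{\omega_j}{\rho_j}\Big). \tag{5}$$

Choose the threshold uniformly at random. For fixed $i$, each of the values $\frac12,\frac32,\dots,w-\frac12$ is taken by $\rho_i$ for at most two thresholds. As $w\le2G$,
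$$\mathbb E[1/\rho_i]\le\frac3w\cdot2\sum_{m=1}^w\frac2m\le\frac{12H}w.$$
Apply Markov's inequality to each sum in (5) separately. For some threshold, the first sum is at most $36H(2k+2)/w$ and the second is at most $36H\|S_I\|_F^2/w$. By (4), expression (5) is then at most $2^{20}k^3H^2\|\Delta\|_N^2$. Adding the outer pairs proves the lemma. ∎

### 4.2 Peeling Tree Algorithm

**Algorithm overview:** Each round starts from a feasible placement $Y$ and rounds the residual $M-D(Y)$ to an integer matrix $E$. It then approximately minimizes $\|E-\Delta(X)\|^2$. On each block we replace this objective by an upper bound that depends on $X$ only through a few integer sums. Dynamic programming minimizes the total of these bounds over all trees and all feasible placements. By the Cut Lemma, the bound is nearly tight for the best placement in some tree.

Fix an accuracy parameter $\theta\le1$ and put $\eta=\theta/(4h\kappa)$. Call a quantity *small* if it is at most $\mathrm{poly}(k,1/\theta,\log G)$.

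**Definition 5 (Compact function).** A function of two placed objects is *compact* if it can be written as $a(p)^TC\,b(q)$, where:

- $a(p)$ and $b(q)$ are integer vectors of small dimension, and $C$ is a rational matrix;
- all integers involved are at most $n^{\text{small}}$ in absolute value;
- this representation can be computed in time $n^{\text{small}}$.

A sum of a small number of compact functions is compact, by concatenation. A product of two is compact, by tensor products. By (2), $S$ is compact. So is the indicator of $s(p)=s$ and $s(q)=s'$. Summing over pairs of scales shows that $g$ is compact.

**Lemma 6.** *There is a small $R$, depending only on $k,\theta,G$, such that every split has a compact function $\tilde\Delta$ of dimension at most $R$ with*
$$(\Delta-\tilde\Delta)^2\le\eta^2g$$
*for all $p=(i,x)$ and $q=(j,x')$ with $(i,j)$ in the block.*

*Proof.* Put $\beta=\eta/17$. For each scale $\sigma$, let $\lambda=\beta\sigma$ and
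$$K_\sigma=\frac\lambda{\lambda+Z}=\int_0^\infty e^{-u}\,e^{-u\|x-x'\|/\lambda}\,e^{-u\|y_i-y_j\|/\lambda}\,du.$$
View $K_\sigma$ as a matrix indexed by the points $(y,x)\in\Gamma\times\Gamma$. It has unit diagonal. By Fact 1 and the Schur product theorem, it is positive semidefinite. Since $\log|\Gamma\times\Gamma|=O(k\log G)$, Fact 2 gives a compact $\tilde K_\sigma$ with $|\tilde K_\sigma-K_\sigma|\le\beta^2$.

Define $\tilde\Delta=S\tilde K_\sigma/\lambda$, where $\sigma=\max(s(p),s(q))$. Summing over pairs of scales shows that $\tilde\Delta$ is compact, with dimension $O(k^2\beta^{-4}\log^3G)$. Since $S=\Delta Z$,
$$|\Delta-\tilde\Delta|\le\frac{|\Delta|\,\lambda}{\lambda+Z}+\frac{\beta|S|}\sigma. \tag{6}$$

Suppose both objects are inner. At a leaf, $\Delta=S=0$. Otherwise $y_i$ and $y_j$ lie on opposite sides of the cut, so $Z\ge\rho_i+\rho_j\ge\sigma$. Then $|\Delta|\le|S|/\sigma$ and $\lambda/(\lambda+Z)\le\beta$. Thus (6) is at most $2\beta|S|/\sigma\le\eta\sqrt g$.

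Suppose one object is outer. Then $x$ and $x'$ are both within $2\sigma$ of $c$, and $\|y_i-y_j\|\le r\le\sigma$. Hence $|S|\le16\sigma^2$. The first term of (6) is at most $\lambda$, because $|\Delta|\le Z$. Thus (6) is at most $17\beta\sigma=\eta\sqrt g$. ∎

Let $E$ be a symmetric integer matrix with zero diagonal and entries at most $5nG^2$ in absolute value. For a given split, apply Lemma 4 with $\gamma=\theta/R$ to the block of $E$, obtaining $\tilde E$. With all matrices restricted to the block, define
$$U(X)=(1+3\theta)\big(\|E\|_F^2+\|\tilde\Delta\|_F^2\big)-2\langle\tilde E,\tilde\Delta\rangle+\frac{2\eta^2}\theta\sum_{i,j}g_{ij}. \tag{7}$$

If $B$ is the matrix of chosen rows, then $\tilde E=(EB^T)(BB^T)^{-1}B$. By Cramer's rule, $\tilde E_{ij}$ is a compact function that ignores the positions. So every term of (7), except the constant $u_0=(1+3\theta)\|E\|_F^2$, is the sum of a compact function over the block. Therefore
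$$U(X)=u_0+\Big(\sum_{i\in N^-}a(i,x_i)\Big)^TC\Big(\sum_{j\in N^+}b(j,x_j)\Big) \tag{8}$$
for a compact triple $(a,C,b)$ that depends on the split but not on $X$. The *value* of a tree and a placement is the weighted sum of $U$ over the nodes.

A *path* $\pi$ is a sequence of splits starting from $[n]$, each followed by a choice of one child. It ends at a set $N_\pi$. The *signature* $f_\pi(i,x)$ concatenates one vector for each split on $\pi$: the vector $a(i,x)$ if the path chose the minus side, and $b(i,x)$ otherwise.

Let $A_\pi(v)$ be the minimum value over trees rooted at $N_\pi$ and feasible placements of $N_\pi$ with $\sum_{i\in N_\pi}f_\pi(i,x_i)=v$. It is $\infty$ if there is no such placement.

**Algorithm Peeling-Tree**
**Input:** $Y$, $E$, $\theta$, and the sets $\Gamma_i$.
**Output:** A feasible placement.

1. Process all paths $\pi$ in order of decreasing length.
   - (a) Suppose $N_\pi$ is a leaf. For each center, list all attainable values $(v,\mathbf a,\mathbf b)$ of $\sum_{i\in N_\pi}(f_\pi,a,b)(i,x_i)$, by adding one object at a time. Let $A_\pi(v)$ be the minimum of $\frac12(u_0+\mathbf a^TC\mathbf b)$ over centers and listed values with first part $v$.
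   - (b) Otherwise, let $\pi^-$ and $\pi^+$ denote the two extensions of $\pi$ by a split. Set
   $$A_\pi(v)=\min\big\{A_{\pi^-}(v^-,\mathbf a)+A_{\pi^+}(v^+,\mathbf b)+u_0+\mathbf a^TC\mathbf b\big\},$$
   where the minimum is over all splits, all $\mathbf a,\mathbf b$, and all $v^-+v^+=v$.
2. Trace back and return a placement that attains the entry of the empty path.

**Algorithm Grid-MDS**
**Input:** An instance of Grid MDS and $\xi\le1/2$.
**Output:** A feasible placement.

1. Set $\theta=\xi^2/65$, and let $Y$ be any feasible placement.
2. Repeat $\lceil\log_2(4nG^2)\rceil$ times:
   - (a) Compute a symmetric integer matrix $E$ with zero diagonal that is entrywise within $1$ of $M-D(Y)$.
   - (b) Replace $Y$ by the output of Peeling-Tree.
3. Return $Y$.

**Theorem 3.** *Algorithm Grid-MDS returns a feasible placement with error at most $(1+2\xi)e^*+7n$ in time $n^{\mathrm{poly}(k,1/\xi,\log G)}$.*

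### 4.3 Proof of Theorem 3

The error bound follows from the guarantee for a single round.

**Lemma 7.** *The output $X$ of Peeling-Tree satisfies, for every feasible $X^*$,*
$$\|E-\Delta(X)\|^2\le\|E-\Delta(X^*)\|^2+13\theta\big(\|E\|^2+\|\Delta(X^*)\|^2\big).$$

We first derive the error bound, and then return to Lemma 7.

**Lemma 8.** *Lemma 7 implies the error bound of Theorem 3.*

*Proof.* Consider one round. For every feasible placement $W$, the numbers $\|E-\Delta(W)\|$ and $e(W)$ differ by at most $n$. Let $X^*$ minimize the former.

Since $Y$ is feasible and $\Delta(Y)=0$, we have $\|E-\Delta(X^*)\|\le\|E\|$. Hence $\|\Delta(X^*)\|\le2\|E\|$. Lemma 7 then gives
$$\|E-\Delta(X)\|\le\|E-\Delta(X^*)\|+\sqrt{65\theta}\,\|E\|\le e^*+n+\xi\,(e(Y)+n).$$
Thus $e(X)\le e^*+3n+\xi\,e(Y)$.

Every entry of $M-D(Y)$ is at most $4nG^2$ in absolute value. This justifies the assumed bound on the entries of $E$, and it shows that the initial error is at most $4n^2G^2$. After all rounds, the error is at most
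$$\frac{e^*+3n}{1-\xi}+n\le(1+2\xi)e^*+7n.\qquad∎$$

*Proof (of Lemma 7).* By (8), the two sides of a split interact only through their sums $\mathbf a$ and $\mathbf b$. Induction from the leaves shows that the algorithm computes every $A_\pi(v)$ correctly. So it returns a placement $X$ that, together with some tree, has minimum value.

We compare values with true costs using the following claim (see Appendix for the proof).

**Claim 1.** *For every split and every placement, with all matrices restricted to the block,*
$$0\le U-\|E-\Delta\|_F^2\le12\theta\big(\|E\|_F^2+\|\Delta\|_F^2\big)+\frac{16\eta^2}\theta\sum_{i,j}g_{ij}.$$

By the left inequality and (3), $\|E-\Delta(X)\|^2$ is at most the minimum value.

Now build a tree for $X^*$ from the root down, using at each node the split given by Lemma 5. Each pair of indices lies in at most $h$ nodes. So the sum of $g(X^*)$ over all blocks is at most $h\kappa\|\Delta(X^*)\|^2$. By the right inequality and (3), the value of this tree with $X^*$ is at most
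$$\|E-\Delta(X^*)\|^2+12\theta\big(\|E\|^2+\|\Delta(X^*)\|^2\big)+\frac{16\eta^2h\kappa}\theta\|\Delta(X^*)\|^2.$$
Since $\eta=\theta/(4h\kappa)$, the last coefficient is at most $\theta$. The lemma follows. ∎

**Running time:** A node has at most $2G(2G+1)^k$ splits, and a path has length at most $h$. So there are $2^{\text{small}}$ paths. A signature has a small number of coordinates, and each coordinate of a sum of signatures is an integer of absolute value at most $n^{\text{small}}$. Hence each table has $n^{\text{small}}$ entries, and each entry takes $n^{\text{small}}$ time to compute. Finite entries are sums of fewer than $2n$ rationals, each with $\text{small}\cdot\log n$ bits. There are $O(\log nG)$ rounds, so the total time is $n^{\mathrm{poly}(k,1/\xi,\log G)}$. This completes the proof of Theorem 3.

## 5 Extension to Constrained MDS

Theorem 3 places no condition on the sets $\Gamma_i$. Some objects may be pinned at known positions, for example, and others may have to avoid obstacles.

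**Theorem 4.** *Let the entries of $M$ be integers in $[0,\Lambda]$, and let $\Gamma_1,\dots,\Gamma_n$ be nonempty subsets of $\{-\Lambda,\dots,\Lambda\}^k$. The minimum stress subject to $x_i\in\Gamma_i$ has a deterministic $(1+\epsilon)$-approximation in time $2^{\mathrm{poly}(k,1/\epsilon,\log n\Lambda)}$.*

*Proof.* For a feasible placement, $M_{ij}^2-D_{ij}^2$ is an integer and $M_{ij}+D_{ij}\le3k\Lambda$. So its error is either $0$ or at least $1/(3k\Lambda)$.

Multiply $M$ and all the sets by $126nk\Lambda/\epsilon$, and apply Theorem 3 with $\xi=\epsilon/12$. In the original units,
$$e(X)\le(1+\epsilon/6)\,e^*+\frac{\epsilon}{18k\Lambda}.$$
If $e^*=0$, this forces $e(X)=0$. Otherwise $e(X)\le(1+\epsilon/3)e^*$, and $(1+\epsilon/3)^2\le1+\epsilon$. ∎

## Appendix A: Proof of Lemma 3

Let $B_{ij}=M_{1i}^2+M_{1j}^2-M_{ij}^2$. Define $B(X)$ in the same way from $D(X)$. Then $B(X)$ is twice the Gram matrix of the vectors $x_i-x_1$.

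Thus $\mathrm{OPT}=0$ exactly when $B$ is positive semidefinite of rank at most $k$ [YH38]. Symmetric Gaussian elimination tests this. If the test succeeds, it gives a placement whose coordinates are rational multiples of square roots of rationals.

Otherwise, $B$ has a nonzero minor of order $k+1$ or a negative principal minor of order at most $k$. The same minor of $B(X)$ is zero or nonnegative, respectively. Since $B$ is integral, the two minors differ by at least $1$.

Suppose that $e(X)\le1$. The entries of $B$ and $B(X)$ are at most $8\Lambda^2$ in absolute value, and they differ by at most $9\Lambda e(X)$. Expanding the determinants gives
$$1\le(k+1)!\,(k+1)\,(8\Lambda^2)^k\cdot9\Lambda\,e(X).$$
Hence $e(X)\ge(2k\Lambda)^{-O(k)}$ for every placement. ∎

## Appendix B: Proof of Claim 1

Write $T=\|E\|_F^2+\|\tilde\Delta\|_F^2$ and $J=\eta^2\sum_{i,j}g_{ij}$. By Lemma 6, $\|\Delta-\tilde\Delta\|_F^2\le J$. By (7),
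$$U=\Psi+3\theta T+2J/\theta,\qquad\text{where }\Psi=T-2\langle\tilde E,\tilde\Delta\rangle.$$

The matrix $\tilde\Delta$ has rank at most $R$, so Lemma 4 gives
$$\big|\Psi-\|E-\tilde\Delta\|_F^2\big|=2\,|\langle E-\tilde E,\tilde\Delta\rangle|\le2\theta\|E\|_F\|\tilde\Delta\|_F\le\theta T.$$
Since $\|E-\tilde\Delta\|_F^2\le2T$, we also have
$$\big|\,\|E-\Delta\|_F^2-\|E-\tilde\Delta\|_F^2\big|\le2\|E-\tilde\Delta\|_F\sqrt J+J\le2\theta T+2J/\theta.$$
Together these give
$$0\le U-\|E-\Delta\|_F^2\le6\theta T+4J/\theta.$$
Finally, $T\le\|E\|_F^2+2\|\Delta\|_F^2+2J$ and $\theta\le1$, which yields the claim. ∎
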